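# A counterexample to the equivariant Nash conjecture

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $G$ be a finite group and $M$ a closed smooth $G$-manifold. An *algebraic model* of $M$ is a nonsingular real algebraic subset of a real representation of $G$, stable under $G$ and equivariantly diffeomorphic to $M$. For the trivial group a model always exists, by the work of Nash [N] and Tognoli [To]. The *equivariant Nash conjecture*, or algebraic realization conjecture ([DMP], [DM]), predicts the same for every $G$, and even for every compact Lie group.

Dovermann and Masuda showed that the existence of a model depends only on the equivariant bordism class of $M$. They deduced the conjecture for groups of odd order and for semifree actions [DM]. It has also been proved for surfaces [KiM], for the product of a group of odd order with an elementary abelian 2-group [DMS], and for groups with cyclic Sylow 2-subgroups [DW]. We show here that it is false in general.

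We write $\mathfrak N_*$ for the unoriented bordism ring. For $q\ge 8$ a power of 2, we put
$$G_q=\langle u,v\mid u^q=v^{q/2}=1,\ vuv^{-1}=u^5\rangle=\mathbb Z/q\rtimes \mathbb Z/(q/2).$$

**Theorem.–** a) *Let $n\ge4$ and $q\ge 2n$. Every nonzero class in $\mathfrak N_n$ with even Euler characteristic contains a connected $G_q$-manifold without algebraic model. Such classes exist for all $n\ge 4$. In particular the conjecture fails for a group of order $32$ acting on a $4$-manifold.*

b) *For each $r$ there is an integer $N(r)$ with the following property. Let $G$ be a finite group which does not contain $(\mathbb Z/2)^{r+1}$, and whose Sylow $2$-subgroups do not embed in $GL_{N(r)}(\mathbb R)$. Then some connected closed $G$-manifold of dimension $\le N(r)$ has no algebraic model.*

We say nothing about dimension 3, and our obstruction vanishes for abelian groups (5.2).

The proof compares algebraic and smooth faithful actions of a 2-group $G$ on a connected $n$-manifold which does not bound. In the algebraic case, a theorem of Haution [H], based on that of Karpenko and Merkurjev [KaM], forces $G$ to embed in $GL_n(\mathbb R)$ (§1). The main point of this note is that smooth actions need not have this property. In §2 we introduce a cohomological invariant $\delta(G)$, which can be much smaller than the dimension of any faithful representation. In §3 and §4 we construct smooth actions in dimension at most $\delta(G)+6$ when all involutions of $G$ are central, and deduce the Theorem. In §5 we show that the dimension is always at least $\delta(G)$.

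## 1. The obstruction

(1.1) Manifolds are smooth, closed and of pure dimension, but not necessarily connected. Homology and cohomology have coefficients in $\mathbb F_2$. We write $\int$ for evaluation on the fundamental class and for integration along the fibre. An action is *generically free* if it is free on a dense open subset. A faithful action of a finite group on a connected manifold is generically free.

(1.2) We will use the following case of [H], Theorem 1:

*Let $X$ be a smooth connected projective variety of dimension $n$ over $\mathbb R$, with an odd Chern number. A finite $2$-group acting faithfully on $X$ embeds in $GL_n(\mathbb R)$.*

The reason is that the Chern number gives a zero-cycle of odd degree on every twist of $X$. This bounds the essential 2-dimension of the group by $n$, and that invariant is the least dimension of a faithful representation [KaM].

**Proposition 1.3.–** *Let $G$ be a finite $2$-group acting faithfully on a connected $n$-manifold $M$ which does not bound. If $M$ has an algebraic model, $G$ embeds in $GL_n(\mathbb R)$.*

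*Proof*: Let $V\subset W$ be a model, and $X_0$ its Zariski closure in $\mathbb P(W\oplus\mathbb R)$. Since $V$ is connected and nonsingular, $X_0$ is irreducible and smooth along $V$. Let $X\to X_0$ be an equivariant projective resolution which is an isomorphism over the smooth locus [Ko].

The points of $X(\mathbb R)\smallsetminus V$ lie over the hyperplane at infinity. They are therefore contained in a proper closed subvariety of the smooth variety $X$, so $V$ is dense in $X(\mathbb R)$. As $V$ is compact, $X(\mathbb R)=V$.

The real cycle class map $CH^*(X)\to H^*(X(\mathbb R))$ is a ring homomorphism which sends $c_i(X)$ to $w_i(X(\mathbb R))$ [BHa]. The degree of a zero-cycle has the same parity as its number of real points, counted with multiplicity. Thus the Chern numbers of $X$ reduce mod 2 to the Stiefel–Whitney numbers of $M$. One of these is nonzero [Th], and (1.2) applies. ∎

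*Remark* 1.4.– To get counterexamples for large $q$, one can replace (1.2) by the following argument. Let $c$ be an odd Chern number of $X$, and $T$ the tangent bundle of $X_{\mathbb C}$. The corresponding monomial $E$ in the classes $\gamma^i(T-n)$ is an equivariant virtual bundle whose Chern character is $c$ times the class of a point. So $E'=E\otimes(\bigoplus_i\Lambda^iT)^{\otimes n}$ has Euler characteristic $2^{n^2}c$.

Let $\sigma\in G$ be a central involution. On each component of its fixed locus, $\sigma$ has the eigenvalue $-1$ on $T$. Hence the $\sigma$-equivariant Chern character of $\bigoplus_i\Lambda^iT$ has no constant term, and its $n$-th power vanishes. By the holomorphic Lefschetz formula [AS], $\sigma$ has trace $0$ on the virtual representation $\chi(E')$. Its $(-1)$-eigenspace therefore has virtual dimension $2^{n^2-1}c$.

For $G=G_q$ and $\sigma=u^{q/2}$, this dimension is divisible by $q/4$, because conjugation by $v$ permutes the primitive $q$-th roots of unity in orbits of that length. Thus $q\le 2^{n^2+1}$.

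## 2. Restriction to the centre

(2.1) Let $G$ be a finite 2-group, and $C\cong(\mathbb Z/2)^c$ its group of central elements of order $\le2$. There are a basis $x_1,\dots,x_c$ of $H^1(C)=\mathrm{Hom}(C,\mathbb Z/2)$ and powers of two $d_1,\dots,d_c$ such that the image of the restriction $H^*(G)\to H^*(C)=\mathbb F_2[x_1,\dots,x_c]$ is
$$D=\mathbb F_2[x_1^{d_1},\dots,x_c^{d_c}]$$
([BHe], [Ku]). Kuhn calls $(d_1,\dots,d_c)$ the *type* of $G$. We put
$$\delta=\delta(G)=\sum_i d_i,\qquad e=\delta-c=\sum_i(d_i-1).$$
We denote by $\mathbb R(x_i)$ the real line on which $C$ acts through $x_i$.

Define operators $\partial^{[a]}$ on $\mathbb F_2[x]$, for $a\in\mathbb N^c$, by $P(x+h)=\sum_a\partial^{[a]}P(x)\,h^a$. They are linearly independent over $\mathbb F_2[x]$, and satisfy $\partial^{[b]}\partial^{[a]}=\binom{a+b}{a}\partial^{[a+b]}$.

**Lemma 2.2.–** *Let $T=\sum_{|a|\le m}t_a\,\partial^{[a]}$, with $t_a\in\mathbb F_2[x]$, be a nonzero operator whose image is contained in $D$. Then $m\ge e$.*

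*Proof*: Decreasing $m$, we may assume that $t_a\ne0$ for some $a$ with $|a|=m$. Let $2^s<d_i$, and let $b$ have $i$-th coordinate $2^s$ and all others zero. The operator $\partial^{[b]}$ kills $D$, so $\partial^{[b]}\circ T=0$. By the Leibniz rule, the terms of highest order give
$$\sum_{|a|=m}t_a\binom{a_i+2^s}{2^s}\partial^{[a+b]}=0 .$$
This binomial coefficient is even exactly when the binary expansion of $a_i$ contains $2^s$. So if $|a|=m$ and $t_a\ne0$, the expansion of $a_i$ contains every $2^s<d_i$. Hence $a_i\ge d_i-1$ for all $i$. ∎

**Proposition 2.3.–** *Let $Y$ be a $G$-manifold of dimension $m$ on which $C$ acts trivially. Assume that $Y$ carries equivariant real line bundles $L_1,\dots,L_c$, with $C$ acting on $L_i$ through $x_i$, and a class $\varphi\in H^m_G(Y)$ with $\int_Y\varphi=1$. Then $m\ge e$.*

*Proof*: Let $\eta_i\in H^1_G(Y)$ and $h_i\in H^1(Y)$ be the equivariant and ordinary first Stiefel–Whitney classes of $L_i$. For $P\in\mathbb F_2[x]$, let $T(P)\in D$ be the restriction to $C$ of the class $\int_Y\varphi\,P(\eta)\in H^*(G)$. We have $T(1)=1$.

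Integration along the fibre commutes with restriction. In $H^*_C(Y)=H^*(Y)[x]$ the class $\eta_i$ becomes $x_i+h_i$. Writing $\varphi_C$ for the restriction of $\varphi$, we get
$$T(P)=\int_Y\varphi_C\,P(x+h)=\sum_{|a|\le m}\Bigl(\int_Y\varphi_C\,h^a\Bigr)\,\partial^{[a]}P ,$$
and Lemma 2.2 applies. ∎

(2.4) Let $f:B\to BG$ be a map from a manifold, $Z\to B$ the associated principal $G$-bundle, and $Y=Z/C$. The covering $Z\to Y$ defines a map $Y\to BC$, and the image of $[Y]$ in $H_*(C)$ is the transfer of $f_*[B]$.

Since $C$ is central, the line bundles $L_i=Z\times_C\mathbb R(x_i)$ on $Y$ are $G$-equivariant, and $C$ acts on $L_i$ through $x_i$. If $\pi:Y\to B$ is the projection and $h_i=w_1(L_i)$, the projection formula gives
$$\int_Y\pi^*w\cdot P(h)=\int_Bw\cdot f^*\mathrm{Tr}_C^G(P)\qquad\text{for } w\in H^*(B),\ P\in H^*(C).$$

**Corollary 2.5.–** *The transfer $\mathrm{Tr}_C^G:H^m(C)\to H^m(G)$ vanishes for $m<e$.*

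*Proof*: Suppose $\mathrm{Tr}_C^G(P)\neq0$. Every mod 2 homology class is represented by a manifold [Th], so there is an $m$-manifold $B$ and a map $f:B\to BG$ with $\int_Bf^*\mathrm{Tr}_C^G(P)=1$. Apply Proposition 2.3 to the manifold $Y$ of (2.4), with $\varphi=P(\eta)$. ∎

## 3. Groups whose involutions are central

In this section we assume that every involution of $G$ belongs to $C$. We put
$$\Sigma=S^{d_1-1}\times\dots\times S^{d_c-1},$$
and let $C$ act on the $i$-th sphere by $\pm1$ through $x_i$. This action is free. It need not extend to $G$, but it does so up to bordism.

**Proposition 3.1.–** *There is a free $G$-manifold $Z$ of dimension $e$ which is bordant to $\Sigma$ as a free $C$-manifold.*

*Proof*: We first show that the class of $\Sigma/C$ in $H_e(C)$ is a transfer from $H_e(G)$. We use the complexes of Benson and Carlson [BC].

Choose $\zeta_i\in H^{d_i}(G)$ restricting to $x_i^{d_i}$, and complete it to a triangle
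$$K_i\longrightarrow\mathbb F_2\xrightarrow{\ \zeta_i\ }\mathbb F_2[d_i]$$
in the bounded derived category of finitely generated $\mathbb F_2G$-modules. Put $K=K_1\otimes\dots\otimes K_c$, with homological grading. Since $x_i^{d_i}$ is the Euler class of $\mathbb R(x_i)^{d_i}$, the restriction of $K$ to $C$ is isomorphic to the chain complex of $\Sigma$, compatibly with the maps to $\mathbb F_2$. In particular this restriction is perfect.

By Chouinard's theorem [C], an $\mathbb F_2G$-module is projective if its restrictions to the elementary abelian subgroups are. These subgroups all lie in $C$. Applying this to a high syzygy of $K$, we see that $K$ is perfect over $G$. So we may take for $K$ a bounded complex of free modules. Since free modules are injective, we may also assume that it vanishes in degrees $>e$.

For a subgroup $H$ of $G$, the norm identifies the complex of coinvariants $K_H$ with the complex of invariants $K^H$. Hence $H_e(K_H)=H_e(K)^H$, and the transfer $H_e(K_G)\to H_e(K_C)$ becomes the inclusion
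$$H_e(K)^G\subset H_e(K)^C .$$
The right hand side is $H_e(\Sigma/C)=\mathbb F_2$. The left hand side is nonzero, because $G$ is a 2-group. So this transfer is bijective. The map $K\to\mathbb F_2$ induces maps $H_e(K_H)\to H_e(H)$ compatible with transfer, which proves our claim.

Choose a class in $H_e(G)$ with transfer $[\Sigma/C]$, represent it by $f:B\to BG$, and define $Z$ and $Y$ as in (2.4). By [CF1], the bordism class of $Y\to BC$ is determined by the numbers $\int_Yw\cdot P(h)$, where $w$ is a monomial in the Stiefel–Whitney classes of $Y$ and $P\in H^*(C)$.

For $w=1$ these numbers agree with those of $\Sigma/C$, by the choice of $f$. If $\deg w>0$, the class $w$ comes from $B$ and $\deg P<e$, so the number vanishes by (2.4) and Corollary 2.5. It vanishes also for $\Sigma/C=\prod_i\mathbb{RP}^{d_i-1}$, whose total Stiefel–Whitney class is $\prod_i(1+h_i)^{d_i}=1$. ∎

**Lemma 3.2.–** *A nonempty manifold of dimension $n\ge2$ with a generically free action of a finite group $\Gamma$ is bordant to a connected manifold with a faithful action of $\Gamma$.*

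*Proof*: If the manifold is not connected, choose two points in different components and in distinct free orbits. Remove the translates of two small discs around them, and glue in $\Gamma\times S^{n-1}\times[0,1]$. This preserves the bordism class and generic freeness, and lowers the number of components. ∎

**Corollary 3.3.–** *Let $F$ be a nonempty manifold with a generically free action of $C$, with $e+\dim F\ge2$. Then $\Sigma\times_CF$ is bordant to a connected manifold with a faithful action of $G$.*

*Proof*: By Proposition 3.1 it is bordant to $Z\times_CF$. Since $C$ is central, $G$ acts on this manifold through $Z$. The stabilizer of the class of $(z,y)$ is the stabilizer of $y$ in $C$. So the action is generically free, and Lemma 3.2 applies. ∎

## 4. Proof of the Theorem

It remains to choose $F$ so that $\Sigma\times_CF$ does not bound. For an $n$-manifold, let $s_n$ be the Stiefel–Whitney number defined by the $n$-th power sum. The ring $\mathfrak N_*$ is polynomial over $\mathbb F_2$, with one generator in each degree $n$ not of the form $2^s-1$, and any manifold with $s_n=1$ can be taken as this generator [Th]. The following computation is due to Stong [St].

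**Lemma 4.1.–** *Let $L_1,\dots,L_k$, with $k\ge2$, be line bundles on an $m$-manifold $B$, and $h_i=w_1(L_i)$. Assume that $\prod_i h_i^{m_i}$ is the only monomial of degree $m$ in the $h_i$ with nonzero integral. Put $n=m+k-1$. Then*
$$s_n\bigl(\mathbb P(L_1\oplus\dots\oplus L_k)\bigr)=\sum_{i=1}^k\binom{n-1}{m_i}\pmod 2 .$$

*Proof*: Let $z$ be the class of the tautological bundle. Since $n>m$, the tangent bundle of $B$ does not contribute, so we must integrate $\sum_i(z+h_i)^n$. Integration along the fibre sends a polynomial $Q(z)$ to the coefficient of $z^{-1}$ in $Q(z)/\prod_j(z+h_j)$, expanded in powers of $z^{-1}$. In $(z+h_i)^{n-1}\prod_{j\ne i}(z+h_j)^{-1}$, the coefficient of $\prod_jh_j^{m_j}$ is $\binom{n-1}{m_i}z^{-1}$. ∎

The next result is a version for the 2-torus of the theorem of Conner and Floyd on classes fibred over a circle [CF2].

**Proposition 4.2.–** *Let $C=(\mathbb Z/2)^2$ and $\Sigma=S^1\times S^1$. Every nonzero class in $\mathfrak N_n$ with even Euler characteristic is represented by $\Sigma\times_CF$, for some generically free $C$-manifold $F$. Such classes exist for all $n\ge4$.*

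*Proof*: We first construct generators of this form. Let $n\ge4$ not be of the form $2^s-1$. If $n$ is even, put $d=1$. If $n=2m+1$, then $m+1$ is not a power of 2, so $\binom mj$ is even for some $j$ with $0<j<m$. In this case put $d=2j$, so that $\binom{n-1}{d}$ is even. In both cases $d\le n-3$.

Let $V=\mathbb R(x_1)\oplus\mathbb R^{d-1}$, let $\gamma$ be the tautological bundle on $\mathbb P(V)$, and let
$$F_n=\mathbb P\bigl(\gamma\oplus\mathbb R(x_2)\oplus\mathbb R^{n-d-2}\bigr)\longrightarrow\mathbb P(V).$$
This is a connected $C$-manifold of dimension $n-2$. The action is faithful, since it is faithful on the fibre over the point $\mathbb R(x_1)$ of $\mathbb P(V)$.

The manifold $M_n=\Sigma\times_CF_n$ is a projective bundle over
$$\Sigma\times_C\mathbb P(V)=\mathbb P(\lambda\oplus\mathbb R^{d-1})\times\mathbb{RP}^1 ,$$
where $\lambda$ is the Möbius bundle over $\mathbb{RP}^1$. The first factor has dimension $d$, and its tautological class $y$ satisfies $y^d=w_1(\lambda)\,y^{d-1}\ne0$. So Lemma 4.1 applies, with $k=n-d$ and $(m_i)=(d,1,0,\dots,0)$:
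$$s_n(M_n)=\binom{n-1}{d}+(n-1)+(n-d-2)\equiv\binom{n-1}{d}+d+1\equiv1\pmod2 .$$

Thus $\mathbb{RP}^2$ and the $M_n$ are polynomial generators of $\mathfrak N_*$. Each $M_n$ fibres over a torus, so it has Euler characteristic $0$, while $\chi(\mathbb{RP}^2)=1$. A class with even Euler characteristic is therefore a sum of products
$$M_j\times M'=\Sigma\times_C(F_j\times M'),$$
with $C$ acting trivially on $M'$. Finally, the products of $M_4$ or $M_5$ with powers of $\mathbb{RP}^2$ give nonzero classes in all dimensions $\ge4$. ∎

**Lemma 4.3.–** *The involutions of $G_q$ are central, and $G_q$ has type $(2,2)$. Every faithful real representation of $G_q$ has dimension $>q/2$.*

*Proof*: The class of $5$ has order $q/4$ in $(\mathbb Z/q)^*$. So $v^{q/4}$ is central, as is $u^{q/2}$. If $u^iv^j$ has order $\le2$, then $q/4$ divides $j$, and hence $q/2$ divides $i$. Thus all involutions lie in $C=\langle u^{q/2},v^{q/4}\rangle\cong(\mathbb Z/2)^2$.

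The natural map $G_{2q}\to G_q$ is a central extension with kernel $(\mathbb Z/2)^2$. The inverse image of $C$ is generated by the elements $u^{q/2}$ and $v^{q/4}$ of $G_{2q}$, which commute and have order 4. So the extension restricts over $C$ to the product of two copies of $\mathbb Z/4\to\mathbb Z/2$. The two components of its class restrict to the squares of a basis of $H^1(C)$, which gives $d_1,d_2\le2$. Since $C$ is generated by squares, $H^1(G_q)\to H^1(C)$ is zero. Therefore $d_1=d_2=2$.

A faithful real representation is the sum of its eigenspaces under $C$. These are stable under $G_q$, and at least two are nonzero. On one of the nonzero ones $u^{q/2}$ acts by $-1$, so the eigenvalues of $u$ there are primitive $q$-th roots of unity. The set of these eigenvalues is stable under $\zeta\mapsto\zeta^5$ and $\zeta\mapsto\zeta^{-1}$. As $5$ and $-1$ generate $(\mathbb Z/q)^*$, this eigenspace alone has dimension $\ge q/2$. ∎

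(4.4) *Proof of* a). Let $\alpha\in\mathfrak N_n$ be nonzero, with even Euler characteristic. By Lemma 4.3, Proposition 4.2 and Corollary 3.3, $\alpha$ contains a connected manifold $M$ with a faithful action of $G_q$. Since $q\ge 2n$, the group $G_q$ does not embed in $GL_n(\mathbb R)$. By Proposition 1.3, $M$ has no algebraic model. ∎

For b) we need a construction for an arbitrary type.

**Proposition 4.5.–** *A finite $2$-group $G$ whose involutions are central acts faithfully on a connected manifold which does not bound, of dimension between $2$ and $\delta(G)+6$.*

*Proof*: Let $t_1$ and $t_2$ be the numbers of indices $i$ with $d_i=1$ and $d_i=2$.

Assume first that $t_2$ is even. Choose $j\in\{1,2,3,4\}$ so that $n=\delta+j-1$ is congruent to $2$ mod $4$, and put
$$F=\mathbb P\bigl(\mathbb R(x_1)\oplus\dots\oplus\mathbb R(x_c)\oplus\mathbb R^j\bigr).$$
The action of $C$ on $F$ is faithful. The coefficient $\binom{n-1}{d_i-1}$ is odd exactly when $d_i\le2$, and $t_1\equiv\delta$ mod 2. Lemma 4.1, applied to $B=\Sigma/C$, gives
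$$s_n(\Sigma\times_CF)\equiv j+t_1+t_2\equiv j+\delta\equiv 1\pmod 2.$$
We conclude by Corollary 3.3, with $n\le\delta+3$.

If $t_2$ is odd, say $d_1=2$, we apply this construction to the indices $i\ge2$ only. This gives a non-bounding manifold of dimension $\le\delta+1$. For the first index we use
$$M_5=S^1\times_{\mathbb Z/2}(S^1\times_{\mathbb Z/2}F_5).$$
The product of the two manifolds has the form $\Sigma\times_CF$ with $F$ generically free, and has dimension $\le\delta+6$. It does not bound, because $\mathfrak N_*$ is a domain. ∎

(4.6) *Proof of* b). Let $S$ be a Sylow 2-subgroup of $G$. Let $A$ be maximal among the normal abelian subgroups of $S$ of exponent dividing 4, and let $H$ be its centralizer in $S$. By Alperin's theorem [A], every element of $H$ of order $\le4$ lies in $A$. So the involutions of $H$ are central in $H$. Moreover $[S:H]\le|\mathrm{Aut}(A)|\le4^{r^2}$.

We claim that $\delta(H)$ is bounded in terms of $r$. A maximal normal abelian subgroup $A'$ of $S$ is its own centralizer, and is generated by $r$ elements. Every 2-subgroup of $\mathrm{Aut}(A')$ is generated by $r(5r-1)/2$ elements, by a lemma of P. Hall [R]. So the number of generators of the subgroups of $S$ is bounded in terms of $r$.

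Symonds proved that the finite 2-groups satisfying such a bound have only finitely many graded cohomology rings [Sy]. By Quillen's theorem [Q], a class in $H^*(H)$ is nilpotent exactly when it vanishes on the unique maximal elementary abelian subgroup of $H$. Thus the quotient of $H^*(H)$ by its nilradical is the algebra $D$ of (2.1). This graded algebra determines $\delta(H)$, which proves the claim.

Let $X$ be the $H$-manifold given by Proposition 4.5. The group $S$ acts faithfully on
$$X'=\mathrm{Map}_H(S,X)\cong X^{[S:H]},$$
which is connected and does not bound. Its dimension is at most a number $N(r)$ depending only on $r$.

The $G$-manifold $G\times_SX'$ is generically free, and consists of an odd number of copies of $X'$. By Lemma 3.2 it is bordant to a connected manifold $M$ with a faithful action of $G$, and $M$ does not bound. If $M$ had an algebraic model, Proposition 1.3 would embed $S$ in $GL_{N(r)}(\mathbb R)$. ∎

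## 5. A lower bound for smooth actions

The following is the smooth substitute for Proposition 1.3. It shows that Proposition 4.5 is sharp up to the constant 6. The projective bundles in the proof play the role of the Severi–Brauer varieties in [KaM].

**Proposition 5.1.–** *Let $G$ be a finite $2$-group acting faithfully on a connected $n$-manifold $M$ which does not bound. Then $n\ge\delta(G)$.*

*Proof*: The normal bundle $N$ of the fixed locus $M^C$ is the sum of its eigenbundles $N_\chi$, for $\chi\in H^1(C)\smallsetminus\{0\}$. Partition $M^C$ according to the ranks $k_\chi$ of these bundles. Since $C$ is central, each piece $F$ is stable under $G$, and the $N_\chi$ are $G$-equivariant.

Let $\omega\in H^n_C(M)$ be a monomial in the equivariant Stiefel–Whitney classes of $M$ with $\int_M\omega=1$. The localization formula [KS] gives
$$1=\sum_F\int_F\frac{\omega|_F}{e_C(N)}\qquad\text{in }\mathbb F_2(x),$$
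where $e_C(N)$ is the equivariant Euler class. Each integrand is a polynomial, with coefficients in $\mathbb F_2(x)$, in the ordinary Stiefel–Whitney classes of $TF$ and of the $N_\chi$. So on some piece $F$, a monomial in these classes has integral 1. Let $\psi\in H^{\dim F}_G(F)$ be the same monomial in the $G$-equivariant classes.

Since $M$ is connected and the action is faithful, the characters $\chi$ with $k_\chi>0$ on $F$ span $H^1(C)$. Choose a basis $\chi_1,\dots,\chi_c$ among them, and let $Y$ be the fibre product over $F$ of the bundles $\mathbb P(N_{\chi_i})$. Then $\dim Y\le n-c$, and $C$ acts trivially on $Y$.

The tautological line bundles $\gamma_i$ are equivariant, and $C$ acts on $\gamma_i$ through $\chi_i$. Suitable tensor products of them give the bundles $L_i$ of Proposition 2.3. The equivariant class $\psi\prod_iw_1(\gamma_i)^{k_{\chi_i}-1}$ has integral 1 on $Y$. That Proposition gives $n-c\ge e$, that is, $n\ge\delta(G)$. ∎

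*Remark* 5.2.– If $G$ is abelian, each cyclic factor of order 2 contributes 1 to $\delta(G)$, and each larger one contributes 2. So $\delta(G)$ is the least dimension of a faithful real representation, and the conclusion of Proposition 1.3 holds for all smooth actions. By contrast, $\delta(G_q)=4$ for every $q$.
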